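# Hilbert's tenth problem for $p$-adic meromorphic functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study existential definability in the field of meromorphic functions on the affine line over $\mathbb C_p$, or over any other complete extension of $\mathbb Q_p$. We work in the language of rings with a constant for the variable, and show that $\mathbb Z$ is existentially definable. Hence Hilbert's Tenth Problem for this field has a negative answer. This was previously known only with an additional predicate for vanishing at $0$. To remove the predicate, we construct an existentially definable set of functions that vanish at $0$ and include all such elements of $\mathbb Q_p(t)$. The witnesses are maps from hyperelliptic curves, in general of infinite genus, to two Tate curves.

## 1. Introduction

The usual way to pass from the undecidability of a ring to that of its fraction field is to define a valuation. Where no definition is available, one adds the valuation to the language, and the original problem remains open.

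Let $k$ be a complete valued extension of $\mathbb Q_p$. Let $A_k$ be the ring of power series in $t$ over $k$ with infinite radius of convergence, and let $M_k$ be its fraction field. We write $\mathcal L_t=\{+,-,\cdot,0,1,t\}$. Lipshitz and Pheidas [8] showed that the positive existential $\mathcal L_t$-theory of $A_{\mathbb C_p}$ is undecidable. Vidaux [14] proved the same for $M_{\mathbb C_p}$ after adding a predicate for "$f(0)=0$". In odd characteristic, Pasten [11] obtained the analogous result, again with vanishing conditions. To our knowledge, both the existential and the full first-order $\mathcal L_t$-theory of $M_{\mathbb C_p}$ have remained open. See [13] for a survey of such problems.

One step of our proof resembles the method by which Dittmann, Jahnke, Krapp and Kuhlmann define valuations on ordered fields [4, Theorem 3.1]. A condition carrying only coarse information about a valuation detects the valuation ring when it is applied to $x^n/b$, where the value of $b$ is not divisible by $n$. This device goes back to J. Robinson's definition of $\mathbb Z_p$ in $\mathbb Q_p$. In [4] the coarse condition comes from the ordering, which is then eliminated for henselian valuations. The order of vanishing on $M_k$ is neither convex nor henselian, so we have to produce the coarse condition ourselves. It will express that a value is even.

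We obtain it from $2$-descent on two quadratic twists. Parity conditions were proposed by Pheidas [12] for the problem over $\mathbb Q$ and feature in its recently announced solution [10]. A pair of twists serves a similar purpose in the work of Bhargava and Burungale [2]. Our main task is to construct the required meromorphic points.

Section 2 collects the analytic background. In Section 3 we introduce the parity condition and the subset of the valuation ring that it defines (Proposition 3.2). Section 4 reduces the construction of a point on one twist to period equations (Proposition 4.2). In Section 5 we solve these for two twists at once (Theorem 5.3), using that $\mathbb Q_p^\times/\{\pm1\}$ is topologically generated by two elements. Section 6 deduces the following, restated as Theorem 6.2 and Corollary 6.3.

**Theorem A (Main Theorem).** *There is an existential $\mathcal L_t$-formula that defines $\mathbb Z$ in $M_k$ for every prime $p$ and every complete extension $k$ of $\mathbb Q_p$. In particular, no algorithm decides whether a polynomial equation with coefficients in $\mathbb Z[t]$ has a solution in $M_k$.*

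## 2. Preliminaries

We call a set *diophantine* if it is defined in $M_k$ by an existential $\mathcal L_t$-formula depending on neither $p$ nor $k$. We denote by $v$ the order of vanishing at $0$, with valuation ring $\mathcal O_v$ and maximal ideal $\mathcal M_v$.

Analytic and meromorphic functions are meant in the rigid analytic sense, and $\|\cdot\|$ denotes a supremum or operator norm. We use the identity theorem and the following standard facts (see [6]).

* The Gauss norms $|\cdot|_r$ on $M_k$ are multiplicative, and $|f'|_r\le |f|_r/r$. An entire function with $|f|_r=o(r)$ is constant.
* Every meromorphic function on the affine line over $\mathbb Q_p$ lies in $M_{\mathbb Q_p}$. If its orders at all points of $\mathbb C_p$ are even, then it is a constant times a square.
* A subset of $\mathbb Q_p$ having finitely many points in each disc is the zero set of an element of $A_{\mathbb Q_p}$ with simple zeros.

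Put $\delta=|p|^3$. Then $\exp$ and $\log$ are inverse isometries between the functions with $\|h\|\le\delta$ and those with $\|h-1\|\le\delta$. If $a\in\mathbb Q_p$ and $|a|\le\delta$, then $\exp(a)$ is a square in $\mathbb Q_p$.

Let $q\in\mathbb Q_p$ with $0<|q|<1$. The $2$-torsion of the Tate curve $\mathbb C_p^\times/q^{2\mathbb Z}$ consists of the classes of $\pm1,\pm q$. An affine change of its $x$-coordinate gives a meromorphic function $x_q$ on $\mathbb G_m$, defined over $\mathbb Q_p$, with $x_q(q^2\xi)=x_q(\xi)=x_q(\xi^{-1})$ and
$$\operatorname{div}x_q=2[q]-2[1],\qquad \operatorname{div}\big((x_q-1)(x_q-\lambda_q)\big)=2[-1]+2[-q]-4[1] \tag{2.1}$$
for some $\lambda_q\in\mathbb Q_p\setminus\{0,1\}$.

Let $F(T)=T(T-1)(T-3)$, and let $E$ be the elliptic curve $s^2=F(t)$ with origin $O$. Its $j$-invariant $2^67^3/9$ is not integral, so $\operatorname{End}(E)=\mathbb Z$. The two parts of the next lemma are due to Berkovich [1] and Vidaux [14], respectively. We include a short proof.

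**Lemma 2.1.** *Let $x,y\in M_k$.*

(i) *If $y^2=F(x)$, then $x\in k$.*

(ii) *If $F(t)y^2=F(x)$ and $y\ne0$, then $\varphi=(x,sy)$ is a morphism $E\to E$ of the form $[n]+T$, with $n\in\mathbb Z\setminus\{0\}$ and $T$ constant. Moreover, $x'=ny$.*

*Proof.* We may assume that $k$ is algebraically closed. We may also assume that $x$ is non-constant, which is automatic in (ii). Put $G=1$ in (i) and $G=F(t)$ in (ii), and let $g=x'/y$. Then $g^2=G\,x'^2/F(x)$.

At a point where $x$ takes one of the values $0,1,3,\infty$ with multiplicity $\nu$, the function $x'^2/F(x)$ has order $\nu-2$. Elsewhere it is regular. So all orders of $g^2$ are at least $-1$, and $g$ is entire.

One of $|x|_r$ and $|x-1|_r$ is at least $1$, and each of the other two factors of $F(x)$ has norm at least $r|x'|_r$. Hence $|g|_r^2\le|G|_r/r^2$. In (i) this gives $g=0$, a contradiction.

In (ii) it shows that $g$ is constant. The analytic map $\varphi\colon E\setminus\{O\}\to E$ then satisfies $\varphi^*\omega=g\omega$, where $\omega=dt/s$. The exponential and logarithm of the formal group give an analytic map $\psi\colon U\to E$ on a small disc $U$ around $O$ with $\psi^*\omega=g\omega$. On the connected space $U\setminus\{O\}$, the map $\varphi-\psi$ has zero differential and so is constant. Thus $\varphi$ extends over $O$ and is algebraic. It follows that $\varphi=[n]+T$ and $g=n\neq0$. ∎

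**Corollary 2.2.** *The field of constants $k$ is diophantine.*

*Proof.* The set $X=\{x\in M_k\mid\exists y\ y^2=F(x)\}$ lies in $k$. It contains a ball of $k$, since $F(p^{-2j})$ is a non-zero square for large $j$ and the non-zero squares are open. Hence $k$ is the set of all $(x_1-x_2)/(x_3-x_4)$ with $x_i\in X$ and $x_3\ne x_4$. ∎

## 3. Parity of Values

We now write down the formula and show that it only accepts elements of $\mathcal O_v$.

For $f,g\in M_k^\times$, write $f\approx g$ if $f/g$ is a constant times a square. For $f,D\in M_k^\times$, write $f\preceq D$ if there are $\lambda\in k\setminus\{0,1\}$ and $x\in M_k\setminus\{0,1,\lambda\}$ such that
$$x\approx Df\qquad\text{and}\qquad(x-1)(x-\lambda)\approx f.$$
Both relations are diophantine by Corollary 2.2. The second depends only on the $\approx$-classes of $f$ and $D$.

**Lemma 3.1.** *If $f\preceq D$ and $v(f)$ is odd, then $v(D)$ is odd.*

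*Proof.* Otherwise $v(x)$ is odd, and in particular non-zero. Then $v((x-1)(x-\lambda))$ is $0$ or $2v(x)$, although it has the parity of $v(f)$. ∎

Let $S$ be the diophantine set of all $z\in M_k$ for which there are $D\in M_k^\times$ and $c\in k^\times$ with
$$tz^2-1\preceq D\qquad\text{and}\qquad t\preceq t(t-c)D. \tag{3.1}$$

**Proposition 3.2.** *We have $S\subseteq\mathcal O_v$.*

*Proof.* By Lemma 3.1, the second relation forces $v(D)$ to be even. The first then forces $v(tz^2-1)$ to be even. If $v(z)<0$, however, this value is $1+2v(z)$. ∎

Call a non-constant $d\in\mathbb Q_p[t]$ *split* if its roots are simple, and its roots and leading coefficient are all squares in $\mathbb Q_p^\times$. We will show that $z\in S$ whenever $tz^2-1$ is split. There are enough such $z$ for our purposes.

**Lemma 3.3.** *Every $z\in\mathbb Q_p[t]$ is a difference $z_1-z_2$ of polynomials over $\mathbb Q_p$ such that both $tz_i^2-1$ are split.*

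*Proof.* Choose a monic polynomial $Z$ of degree $N>\max(\deg z,0)$ whose roots are distinct squares in $\mathbb Q_p^\times$. For small $\varepsilon\in\mathbb Q_p^\times$, put $z_1=z+Z/\varepsilon$ and $z_2=Z/\varepsilon$.

The monic polynomial $\varepsilon(Yz_i(Y^2)-1)$ is close to $YZ(Y^2)$. By Hensel's Lemma it therefore has $2N+1$ distinct roots in $\mathbb Q_p$. Since $Yz_i(Y^2)$ is odd, these roots are non-zero and no two are opposite. Their squares are thus $2N+1$ distinct roots of $tz_i^2-1$. This polynomial has degree $2N+1$ and leading coefficient $\varepsilon^{-2}$. ∎

## 4. Periods

In this section and the next, all functions are defined over $\mathbb Q_p$.

Away from its zeros and poles, a meromorphic function $f$ gives a map to a Tate curve. We replace each zero or pole by two nearby branch points and correct the map so that it extends across them. The obstructions are periods, as in the theory of Mumford curves [9]. We compute them by a non-archimedean form of the jump problem used for degenerating Riemann surfaces (cf. [7]).

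First consider a single disc $\Delta_b=\{|t-b|\le r_b\}$, with $b\in\mathbb Q_p$ and $r_b\in p^{\mathbb Z}$. Let $e_b\in\mathbb Q_p^\times$ satisfy $\theta_b:=|e_b|/r_b\le\delta$. The equation
$$t-b=(s+e_b)^2/s$$
identifies $\{|s|\ge r_b\}$ with $\{|t-b|\ge r_b\}$. It also makes the annulus $\{|e_b|^2/r_b\le|s|\le r_b\}$ a double cover of $\Delta_b$, with involution $\iota(s)=e_b^2/s$. The fixed points $-e_b$ and $e_b$ lie over $b$ and $b+4e_b$, respectively. The $\iota$-invariant meromorphic functions on the annulus are exactly the meromorphic functions on $\Delta_b$.

An analytic function $h$ on $\Delta_b$ has a Laurent expansion$$h=\gamma_b(h)+H(s)+H(\iota s). \tag{4.1}$$
Here $\gamma_b(h)\in\mathbb Q_p$ satisfies $|\gamma_b(h)|\le\|h\|$, and $H=\sum_{i\ge1}a_is^i$ with $|a_i|r_b^i\le\|h\|$. On $\{|t-b|\ge r_b\}$ we define
$$T_bh=-2H(e_b^2/s),\qquad L_b=\log\frac{s}{t-b}=-2\log(1+e_b/s).$$
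Since $h(b)=\gamma_b(h)+2H(-e_b)$, we have
$$\|T_bh\|\le\theta_b^2\|h\|,\qquad\|L_b\|\le\theta_b,\qquad|\gamma_b(h)-h(b)|\le\theta_b\|h\|. \tag{4.2}$$
We also allow $e_b=0$. In that case we put $T_b=0$, $L_b=0$ and $\gamma_b(h)=h(b)$.

A *frame* is a non-empty set $B\subseteq\mathbb Q_p$ together with pairwise disjoint discs $\Delta_b$ for $b\in B$, of which each bounded set meets only finitely many. A family of *widths* is a family $e=(e_b)_{b\in B}$ as above, with $\theta_b\to0$ if $B$ is infinite.

Let $W_B$ be the Banach space of bounded families $(h_b)_{b\in B}$, with $h_b$ analytic on $\Delta_b$. Given integers $m_b$ and $\kappa\in W_B$, consider the system
$$h_b=\kappa_b+\sum_{a\ne b}(m_aL_a+T_ah_a)\big|_{\Delta_b}\qquad(b\in B). \tag{4.3}$$
By (4.2) the sums converge, and the right-hand side is a contraction in $h$. So there is a unique solution $h\in W_B$. We put $P_e(\kappa)=(\gamma_b(h_b))_b$, and write $\Lambda_e$ for the linear map obtained in the same way when all $m_b$ are $0$. Then
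$$P_e(\kappa+\kappa')=P_e(\kappa)+\Lambda_e(\kappa')\qquad(\kappa,\kappa'\in W_B). \tag{4.4}$$

**Lemma 4.1.** *Let $\|\kappa\|\le\delta$.*

(i) *We have $\|h\|\le\delta$ and $\|\Lambda_e\|\le1$. Moreover, $\Lambda_e$ is the identity on families of constants.*

(ii) *Let $e^0$ arise from $e$ by replacing the widths on some $N\subseteq B$ by $0$. Suppose that $\theta_a\le\eta$ for $a\in N$. Then*
$$\|P_e(\kappa)-P_{e^0}(\kappa)\|\le\eta\qquad\text{and}\qquad\|\Lambda_e-\Lambda_{e^0}\|\le\eta.$$
*The components of $P_{e^0}(\kappa)$ outside $N$ agree with those computed in the frame $B\setminus N$.*

*Proof.* Part (i) follows from (4.2), the ultrametric inequality and the fact that each $T_a$ kills constants.

For (ii), let $h^0$ be the solution for $e^0$. Subtracting the two systems gives
$$h_b-h^0_b=\sum_{a\ne b}T_a(h_a-h^0_a)+\sum_{a\in N\setminus\{b\}}(m_aL_a+T_ah_a^0),$$
where the operators are those of $e$. Hence $\|h-h^0\|\le\eta$. If all $m_a$ are $0$, then $\|h-h^0\|\le\eta\|\kappa\|$. The last estimate in (4.2) now yields both inequalities. Finally, points of width $0$ contribute nothing to the sums in (4.3). ∎

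We say that $f\in M_{\mathbb Q_p}^\times$ is *adapted* to the frame if $B$ is exactly its set of zeros and poles, and on each $\Delta_b$ we are given an expression
$$f=c_b(t-b)^{m_b}\exp(\kappa_b),\qquad c_b\in\mathbb Q_p^\times,\quad\|\kappa_b\|\le\delta.$$
If $e_b\neq0$, the *period* of $f$ at $b$ is
$$\Pi_b=c_b\,e_b^{m_b}\exp\big(P_e(\kappa)_b\big)\in\mathbb Q_p^\times.$$

**Proposition 4.2.** *Let $f$ be adapted to a frame $B$ with non-zero widths, and let $q\in\mathbb Q_p$ with $0<|q|<1$. Let $D\in A_{\mathbb Q_p}$ have simple zeros at the points $b$ and $b+4e_b$ for $b\in B$, and no other zeros. If all periods of $f$ lie in $q^{\mathbb Z}$, then $f\preceq D$ in $M_{\mathbb Q_p}$.*

*Proof.* Let $h$ solve (4.3). Let $\Omega$ be the set where $|t-b|\ge r_b$ for all $b\in B$. On $\Omega$ we have the nowhere vanishing analytic function
$$\xi=f\cdot\exp\sum_{a\in B}(m_aL_a+T_ah_a).$$
Fix $b$ and expand $h_b$ as in (4.1). By (4.3), the restriction of $\xi$ to the circle $|t-b|=r_b$ is
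$$\xi_b(s)=\Pi_b\,(s/e_b)^{m_b}\exp\big(H(s)-H(\iota s)\big).$$
This expression is analytic and nowhere vanishing on the whole annulus over $\Delta_b$. It is non-constant because $m_b\ne0$.

We have $\xi_b(s)\xi_b(\iota s)=\Pi_b^2\in q^{2\mathbb Z}$. Thus $x_q\circ\xi_b$ is $\iota$-invariant and descends to $\Delta_b$. Since $\Omega$ and the discs form an admissible covering of the affine line, these functions and $x_q\circ\xi$ glue to a non-constant $x\in M_{\mathbb Q_p}$.

We compute the parities of the orders of $x$ and of $w=(x-1)(x-\lambda_q)$. Near a point that is not a zero of $D$, the function $x$ is the composite of $x_q$ with an analytic function. Both orders are then even by (2.1).

Now let $s_0=\pm e_b$. The local parameter $\pi=(s-s_0)/(s+s_0)$ changes sign under $\iota$. So $\zeta=\xi_b/\xi_b(s_0)$ satisfies $\zeta(\pi)\zeta(-\pi)=1$, and therefore $\zeta-1$ has odd order in $\pi$. Also $t-t(s_0)$ has order $2$ in $\pi$. By (2.1) we obtain the following at the point $t(s_0)$.

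* If $\xi_b(s_0)\in q^{\mathbb Z}$, then $x$ has odd order and $w$ has even order.
* If $\xi_b(s_0)\in -q^{\mathbb Z}$, then $x$ has even order and $w$ has odd order.

We have $\xi_b(e_b)=\Pi_b$ and $\xi_b(-e_b)=(-1)^{m_b}\Pi_b$. So the second case occurs exactly at the points $b$ with $m_b$ odd. Hence all orders of $x/(Df)$ and of $w/f$ are even, which gives $x\approx Df$ and $w\approx f$. ∎

## 5. Simultaneous Twists

To satisfy (3.1) we must solve two period equations at each non-zero point of the frame, with only one width at our disposal. We first solve them approximately, using two different Tate parameters. We then remove the error by adding zeros and poles far away, and repeat the process for these new points.

Fix $u\in\mathbb Z_p^\times$ such that $\pm u^{\mathbb Z}$ is dense in $\mathbb Z_p^\times$. One can take a primitive root modulo $p^2$ if $p$ is odd, and $5$ if $p=2$. Put
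$$q=p,\qquad\tilde q=pu.$$

**Lemma 5.1.** *Let $m\in\{1,2,-2\}$ and $\tilde m\in\{2,-2\}$. Let $\alpha$ be an $m$-th power and $\tilde\alpha$ a square in $\mathbb Q_p^\times$, and let $0<\tau\le\delta$. Then there are arbitrarily small $e\in\mathbb Q_p^\times$ such that*
$$\alpha e^m\in q^{\mathbb Z}\qquad\text{and}\qquad\tilde\alpha e^{\tilde m}\in\tilde q^{\mathbb Z}\exp(\varepsilon)\ \text{ for some }\varepsilon\text{ with }|\varepsilon|\le\tau.$$

*Proof.* Write $\alpha=\beta^{-m}$, $\tilde\alpha=\tilde\beta^{-\tilde m}$ and $\beta/\tilde\beta=p^\nu w$, with $w\in\mathbb Z_p^\times$. There are arbitrarily large $j$ with $|w^2u^{-2j}-1|\le\tau$. For $e=\beta p^{j-\nu}$ we get $\alpha e^m=p^{m(j-\nu)}$ and $\tilde\alpha e^{\tilde m}=\tilde q^{\,j\tilde m}(wu^{-j})^{\tilde m}$. ∎

**Lemma 5.2.** *Let $B$ be a finite frame, and let $Z\subseteq\mathbb Q_p$ be an infinite set disjoint from its discs. If a continuous linear form $\mu$ on $W_B$ vanishes on $1/(a-t)$ for all $a\in Z$, then $\mu=0$.*

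*Proof.* Let $\mu_b$ be the component of $\mu$ at $b$. Choose $r_b'>r_b$ in $|\mathbb C_p^\times|$ so that the enlarged closed discs remain disjoint. The series
$$G_b(a)=\sum_{i\ge0}\mu_b\big((t-b)^i\big)\,(a-b)^{-i-1}$$
converges for $|a-b|\ge r_b'$. So $\sum_bG_b$ is analytic on the connected affinoid in $\mathbb P^1$ given by all these inequalities. It vanishes on $Z$, and hence identically.

On the circle $|a-b|=r'_b$, the series $G_b$ involves only negative powers of $a-b$, while the other summands involve only non-negative powers. Hence $G_b=0$, and so $\mu_b=0$. ∎

**Theorem 5.3.** *Let $d\in\mathbb Q_p[t]$ be split. Then there are $D\in A_{\mathbb Q_p}\setminus\{0\}$ and $c\in\mathbb Q_p^\times$ such that $d\preceq D$ and $t\preceq t(t-c)D$ in $M_{\mathbb Q_p}$.*

*Proof.* We construct finite frames $B_0\subseteq B_1\subseteq\cdots$ containing $0$, and rational functions $f_n$ and $\tilde f_n$. Data attached to $\tilde f_n$ carry a tilde. Discs, non-zero widths and the constants $c_b,\tilde c_b$ are never changed once chosen. Putting $B_{-1}=\emptyset$, we require the following at stage $n$.

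(a) The quotients $f_n/d$ and $\tilde f_n/t$ are squares in $\mathbb Q_p(t)$. The function $f_n$ is adapted to $B_n\setminus\{0\}$, and $\tilde f_n$ is adapted to $B_n$.

(b) For $b\in B_n\setminus B_0$, both $b$ and $d(b)$ are squares in $\mathbb Q_p^\times$, and $m_b,\tilde m_b\in\{2,-2\}$.

(c) Non-zero widths have been chosen on $B_{n-1}$. Extend them by $0$ to a family $e^0$ on $B_n$. With respect to $e^0$, the periods of $f_n$ on $B_{n-1}\setminus\{0\}$ lie in $q^{\mathbb Z}$, and those of $\tilde f_n$ on $B_{n-1}$ lie in $\tilde q^{\mathbb Z}$.

We start with $f_0=d$ and $\tilde f_0=td^2$. The frame $B_0$ consists of $0$ and the roots of $d$, with sufficiently small discs. Now suppose that stage $n$ has been reached, and let $N=B_n\setminus B_{n-1}$.

**Step 1:** *Choice of a space of corrections.*

Choose a radius $R_n\in p^{\mathbb Z}$, larger than $n$ and than all earlier $R_j$, such that $\{|t|\le R_n\}$ contains all discs of $B_n$. Let $Z$ be the open set of squares $a\in\mathbb Q_p$ with $|a|>R_n$. Since the leading coefficient of $d$ is a square, we can take $R_n$ so large that $d(a)$ is a non-zero square for all $a\in Z$.

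For widths $e$ on $B_n$, define
$$J_e\colon W_{B_n}^2\to\mathbb Q_p^{B_n\setminus\{0\}}\times\mathbb Q_p^{B_n},\qquad J_e(\phi_1,\phi_2)=\big(2\Lambda_e(\phi_1+\phi_2),\ 2\tilde\Lambda_e(\phi_1-\phi_2)\big).$$
Here $\Lambda_e$ and $\tilde\Lambda_e$ refer to the frames $B_n\setminus\{0\}$ and $B_n$, respectively. By Lemma 4.1(i), the map $J_e$ is surjective and has norm at most $1$.

Choose disjoint infinite sets $Z_1,Z_2\subseteq Z$. Let $V_i$ be the $\mathbb Q_p$-span of the functions $1/(a-t)$ with $a\in Z_i$. By Lemma 5.2, no non-zero linear form on the target vanishes on $J_{e^0}(V_1\times V_2)$. So $J_{e^0}$ restricts to a bijection $J$ from some finite-dimensional subspace $V\subseteq V_1\times V_2$ onto the target. Give $V$ the supremum norm on $\{|t|\le R_n\}$, and put $C=\|J^{-1}\|\ge1$.

Choose $0<\sigma\le\delta^{n+1}$ so small that the following hold on the ball $\|\phi\|\le\sigma$ in $V$.

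* The zeros and poles of $1+\phi_1$ and of $1+\phi_2$ are simple and lie in $Z$, and none is shared by the two functions.
* The map $\phi\mapsto\log(1+\phi)-\phi$, taken componentwise, has Lipschitz constant less than $1/C$.

The first condition can be met by Hensel's Lemma. Indeed, only finitely many poles occur in $V$. For small $\phi$, the numerator of $1+\phi_i$ over the common denominator is monic and close to that denominator. It therefore has exactly one root near each root of the denominator, and this root lies in $\mathbb Q_p$. If the two roots coincide, they cancel.

Put $\tau=\sigma/C$.

**Step 2:** *Choice of the widths on $N$.*

For $b\in N$, put $\tilde\alpha_b=\tilde c_b\exp(\tilde P_{e^0}(\tilde\kappa)_b)$. If $b\ne0$, also put $\alpha_b=c_b\exp(P_{e^0}(\kappa)_b)$.

Let $b\neq0$. By (a), the element $\tilde\alpha_b$ is $b$ times a square, and so is a square. If $b$ is a root of $d$, then $(m_b,\tilde m_b)=(1,2)$. Otherwise (b) applies, and $\alpha_b$ is a square because it is $d(b)$ times a square. In either case we choose $e_b$ by Lemma 5.1, with $\theta_b\le\tau$.

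For $b=0$ we have $\tilde m_0=1$, and we choose $e_0\in\tilde\alpha_0^{-1}\tilde q^{\mathbb Z}$ with $\theta_0\le\tau$.

Let $e$ be the resulting family of non-zero widths on $B_n$. By (c) and Lemma 4.1(ii), all periods of $f_n$ and $\tilde f_n$ with respect to $e$ satisfy
$$\Pi_b\in q^{\mathbb Z}\exp(\varepsilon_b),\qquad\tilde\Pi_b\in\tilde q^{\mathbb Z}\exp(\tilde\varepsilon_b),\qquad|\varepsilon_b|,|\tilde\varepsilon_b|\le\tau. \tag{5.1}$$
The same lemma gives $\|J_e-J_{e^0}\|\le\tau<1/C$.

**Step 3:** *Removal of the errors.*

Put $\Phi(\phi)=J_e(\log(1+\phi))$. On the ball $\|\phi\|\le\sigma$ in $V$, the map $\Phi-J$ vanishes at $0$ and has Lipschitz constant less than $1/C$. Hence
$$\phi\mapsto-J^{-1}\big((\varepsilon,\tilde\varepsilon)+(\Phi-J)(\phi)\big)$$
is a contraction of this ball into itself. Its fixed point $\phi$ satisfies $\Phi(\phi)=-(\varepsilon,\tilde\varepsilon)$. With $\rho_i=1+\phi_i$, define
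$$f_{n+1}=f_n\,\rho_1^2\rho_2^2,\qquad\tilde f_{n+1}=\tilde f_n\,\rho_1^2\rho_2^{-2}.$$
Form $B_{n+1}$ by adding the zeros and poles of $\rho_1$ and $\rho_2$, with sufficiently small discs outside $\{|t|\le R_n\}$. On the old discs, add $2\log\rho_1+2\log\rho_2$ to $\kappa$, and $2\log\rho_1-2\log\rho_2$ to $\tilde\kappa$.

Conditions (a) and (b) hold by the choice of $\sigma$. When the new points have width $0$, the periods on $B_n$ can be computed in the old frames, by Lemma 4.1(ii). By (4.4), they are the periods in (5.1) multiplied by $\exp(-\varepsilon_b)$ and $\exp(-\tilde\varepsilon_b)$, respectively. This proves (c) at stage $n+1$.

**Step 4:** *Passage to the limit.*

The union $B=\bigcup_nB_n$ is a frame. The chosen $e_b$ form a family of widths, since $\theta_b\le\delta^{n+1}$ outside $B_{n-1}$. On $\{|t|\le R_n\}$, both $f_{n+1}/f_n$ and $\tilde f_{n+1}/\tilde f_n$ differ from $1$ by at most $\delta^{n+1}$. So the corresponding infinite products define $f,\tilde f\in M_{\mathbb Q_p}$, adapted to $B\setminus\{0\}$ and $B$, respectively. Comparing orders gives $f\approx d$ and $\tilde f\approx t$.

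Fix $b\in B\setminus\{0\}$, and take $n$ with $b\in B_{n-1}$. Replace all widths outside $B_{n-1}$ by $0$, and then replace the functions $\kappa_a$ for $a\in B_{n-1}\setminus\{0\}$ by those of stage $n$. By Lemma 4.1 and (4.4), each replacement changes $P_e(\kappa)_b$ by at most $\delta^{n+1}$.

Thus the period of $f$ at $b$ is the limit of the periods in (c). It is non-zero, and so it lies in $q^{\mathbb Z}$. Likewise, all periods of $\tilde f$ lie in $\tilde q^{\mathbb Z}$.

Let $D\in A_{\mathbb Q_p}$ have simple zeros exactly at the points $b$ and $b+4e_b$ for $b\in B\setminus\{0\}$. Proposition 4.2 gives $f\preceq D$ and $\tilde f\preceq t(t-4e_0)D$. The theorem follows with $c=4e_0$. ∎

## 6. The Integers

We can now replace the vanishing predicate. As in work on function fields (cf. [5, Section 1]), it suffices to have a subset of $\mathcal M_v$ that is correct on a suitable subfield.

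**Theorem 6.1.** *There is a diophantine set $I$ with $\mathcal M_v\cap\mathbb Q_p(t)\subseteq I\subseteq\mathcal M_v$.*

*Proof.* Existential formulas that hold in $M_{\mathbb Q_p}$ also hold in $M_k$. So Proposition 3.2, Lemma 3.3 and Theorem 5.3 give
$$\mathbb Q_p[t]\subseteq S-S\subseteq\mathcal O_v.$$
Every element of $\mathcal M_v\cap\mathbb Q_p(t)$ has the form $ta/(1+tb)$ with $a,b\in\mathbb Q_p[t]$. Hence we can take $I=\{ta/(1+tb)\mid a,b\in S-S\}$. ∎

The remaining argument is Denef's [3], which was adapted to meromorphic functions in [14].

**Theorem 6.2.** *There is an existential $\mathcal L_t$-formula that defines $\mathbb Z$ in $M_k$ for every prime $p$ and every complete extension $k$ of $\mathbb Q_p$.*

*Proof.* By Corollary 2.2 and Theorem 6.1, it suffices to show that an element $c\in k^\times$ is an integer if and only if there are $x,y\in M_k$ with
$$y\ne0,\qquad F(t)y^2=F(x),\qquad x\in I,\qquad\frac{x}{ty}-c\in I. \tag{6.1}$$
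Let $Q$ be the $2$-torsion point $(0,0)$ of $E$.

Suppose that (6.1) holds. By Lemma 2.1(ii), the map $\varphi=(x,sy)$ is an unramified morphism $E\to E$, and $x'=ny$ for a non-zero integer $n$. Since $x(0)=0$, the map $\varphi$ fixes $Q$, and therefore $v(x)=1$. Thus $x/(ty)=nx/(tx')$ takes the value $n$ at $0$, and $c=n$.

Conversely, let $c=n$ be a non-zero integer. The morphism $\varphi=[n]+(1-n)Q$ is defined over $\mathbb Q$, fixes $Q$ and commutes with $[-1]$. So $\varphi=(x,sy)$ with $x,y\in\mathbb Q(t)$ and $x'=ny$. The same computation shows that $x$ and $x/(ty)-n$ vanish at $0$. They lie in $I$ by Theorem 6.1. ∎

**Corollary 6.3.** *No algorithm decides whether a polynomial with coefficients in $\mathbb Z[t]$ has a zero in $M_k$. Moreover, the first-order theory of $M_k$ in the language of rings, without parameters, is undecidable.*

*Proof.* Since $t$ is not a square, $a^2-tb^2=0$ is equivalent to $a=b=0$. Products and inverses deal with disjunctions and inequations. Thus every existential formula can be effectively converted into a single existentially quantified equation. The first claim now follows from Theorem 6.2 and the unsolvability of Hilbert's Tenth Problem over $\mathbb Z$.

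For the second claim, treat $t$ as a variable in the resulting definition of the natural numbers. Consider the arithmetic sentences that hold for every value of $t$ at which this definition yields a model of Robinson arithmetic. They form a consistent extension of Robinson arithmetic, and hence an undecidable set. Since Robinson arithmetic is finitely axiomatised, this set reduces to the theory of $M_k$. ∎

**Remark 6.4.**

(i) Since the formula in Theorem 6.2 is existential and uniform, it also defines $\mathbb Z$ in every field between $M_{\mathbb Q_p}$ and $M_k$.

(ii) We have not shown that the whole of $\mathcal O_v$ is definable in $M_k$.

(iii) Vidaux's theorem with the vanishing predicate also holds in residue characteristic $0$. Our argument does not cover that case, since Lemma 5.1 depends on the structure of $\mathbb Q_p^\times$. Nor does it decide the problem for $\mathbb C_p(t)$, since the witnesses are in general transcendental functions.

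## References

[1] V. G. Berkovich, *Spectral Theory and Analytic Geometry over Non-Archimedean Fields*, Math. Surveys Monogr. 33 (Amer. Math. Soc., Providence, RI, 1990).

[2] M. Bhargava and A. Burungale, 'A Diophantine definition of $\mathbb Z$ in $\mathbb Q$', Preprint, 2026, arXiv:2611.16130.

[3] J. Denef, 'The Diophantine problem for polynomial rings and fields of rational functions', *Trans. Amer. Math. Soc.* 242 (1978) 391–399.

[4] P. Dittmann, F. Jahnke, L. S. Krapp and S. Kuhlmann, 'Definable valuations on ordered fields', *Model Theory* 2 (2023) 101–120.

[5] K. Eisenträger and A. Shlapentokh, 'Hilbert's Tenth Problem over function fields of positive characteristic not containing the algebraic closure of a finite field', *J. Eur. Math. Soc.* 19 (2017) 2103–2138.

[6] J. Fresnel and M. van der Put, *Rigid Analytic Geometry and Its Applications*, Progr. Math. 218 (Birkhäuser, Boston, 2004).

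[7] S. Grushevsky, I. Krichever and C. Norton, 'Real-normalized differentials: limits on stable curves', *Russian Math. Surveys* 74 (2019) 265–324.

[8] L. Lipshitz and T. Pheidas, 'An analogue of Hilbert's tenth problem for $p$-adic entire functions', *J. Symb. Log.* 60 (1995) 1301–1309.

[9] Yu. Manin and V. Drinfeld, 'Periods of $p$-adic Schottky groups', *J. Reine Angew. Math.* 262/263 (1973) 239–247.

[10] OpenAI, 'Hilbert's tenth problem over the rational numbers', Preprint, 2026, github.com/openai/math.

[11] H. Pasten, 'Definability of Frobenius orbits and a result on rational distance sets', *Monatsh. Math.* 182 (2017) 99–126.

[12] T. Pheidas, 'An effort to prove that the existential theory of $\mathbb Q$ is undecidable', *Contemp. Math.* 270 (2000) 237–252.

[13] T. Pheidas and K. Zahidi, 'Undecidability of existential theories of rings and fields: a survey', *Contemp. Math.* 270 (2000) 49–105.

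[14] X. Vidaux, 'An analogue of Hilbert's 10th problem for fields of meromorphic functions over non-Archimedean valued fields', *J. Number Theory* 101 (2003) 48–73.
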